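# Parametric search without parallelism: reverse shortest paths and shortcut Fréchet distance in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given n points in the plane, two of which are s and t, and an integer k, the *reverse shortest path* problem asks for an s–t path with at most k edges whose longest edge is as short as possible. The decision version takes O(n log n) time, but the best known bound for the optimization problem is the randomized Õ(n^{9/8}) of Chan and Huang. We give a deterministic O(n log⁹ n) algorithm. We also compute the discrete Fréchet distance with one-sided shortcuts in O(n log⁵ n) deterministic time for an arbitrary distance function. The previous bound was Õ(n^{8/7}), in the plane. Both results follow from a general theorem that turns a sequential decision procedure with monotone progress into an optimization algorithm with polylogarithmic overhead.

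## 1. Introduction

We work in the real RAM, as does the prior work below, so running times do not depend on the precision or spread of the input. Õ hides polylogarithmic factors and O\* hides subpolynomial factors.

### The problems

**Reverse shortest path (RSP).** Let V be a set of n objects with a distance function δ. The graph G_r has an edge from u to v when δ(u,v) ≤ r. Given distinct s,t ∈ V and 1 ≤ k < n, find the least r for which G_r has an s–t path with at most k edges. For points in the Euclidean plane, G_r is a unit-disk graph.

**Discrete Fréchet distance with one-sided shortcuts.** Two frogs traverse two point sequences from start to end, moving one at a time. The first may jump forward by any amount, and the second must visit every point. Minimize the largest distance between the frogs.

### Previous results

Both problems have near-linear decision procedures in the plane: breadth-first search (BFS) and a greedy scan, respectively. Megiddo's parametric search [14] needs an efficient *parallel* decision procedure, and none is known for either problem.

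For unit-disk RSP, the history is as follows.

- Cabello and Jejčič [5] noted an Õ(n^{4/3}) bound from distance selection.
- Wang and Zhao [15] obtained Õ(n^{5/4}).
- Kaplan, Katz, Saban and Sharir [10] obtained O\*(n^{6/5}). They used the shrink-and-bifurcate technique, which Ben Avraham et al. [4] had introduced to get the same bound for the Fréchet problem.
- Chan and Huang [7] obtained Õ(n^{9/8}), and also Õ(n^{8/7}) for the Fréchet problem.

To my knowledge, these last bounds are the best known. Chan and Huang wrote of this class of problems that "the ideal goal of obtaining near-linear time at the moment seems far out of reach."

### New results

| Problem | Best previous bound | This paper |
|---|---|---|
| RSP, unit-disk graphs | Õ(n^{9/8}), randomized [7] | **O(n log⁹ n)**, deterministic |
| Fréchet distance with one-sided shortcuts | Õ(n^{8/7}), randomized, planar [7] | **O(n log⁵ n)**, deterministic, any distance function |
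| RSP, disks of arbitrary radii | O\*(n^{6/5}), randomized [7] | **Õ(n)** expected |
| RSP, disjoint segments | Õ(n^{8/7}), randomized, polynomial spread [7] | **Õ(n)** expected, any spread |
| RSP, points in ℝ³ | O\*(n^{29/21}) [12] | **O(n^{4/3+ε})** |

The first four bounds are optimal up to logarithmic factors. The general theorem (Theorem 1) and the Fréchet result use no outside results. The RSP results use known dynamic closest-pair structures as black boxes.

### The idea

Our use of cheap tests resembles that in the tree p-center algorithm of Banik, Bhattacharya, Das, Kameda and Song [3]; see also Frederickson [9]. They preprocess once, independently of the parameter, and then *truncate* the feasibility test, so that its cost depends only on the part of the input it explores. A sequential parametric search can then afford many tests.

BFS can be truncated in the same way. With a parameter-independent data structure, m further steps cost Õ(m) time for any r. The difficulty is that a truncated BFS does not tell us whether r is feasible.

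We therefore use truncated tests as *predictors*. We guess how much progress the optimal run makes in its next m steps. A value r is predicted to be too large if it makes more progress than that. Under this prediction we recursively simulate a short piece of the m steps, and then check the piece with two real tests. If the check fails, we lose only that piece, and the range of possible guesses is halved, as in the halving algorithm of mistake-bound learning [13].

With b pieces there are thus at most b + O(log n) recursive calls. For b = Θ(log² n), the wasted work multiplies the total by only a constant over all levels of the recursion. Speculative simulation also underlies bifurcation [4], but we follow a single branch and never count or select distances.

## 2. Monotone processes

Write [A] for 1 if the statement A holds and 0 otherwise.

A **process of length N** assigns a *key* K(w) ∈ ℝ ∪ {−∞,+∞} to binary strings w of length less than N. Each real r determines a **transcript** σ(r) = σ₁(r)…σ_N(r) by

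$$\sigma_i(r)=\big[\,K(\sigma_1(r)\cdots\sigma_{i-1}(r))\le r\,\big].$$

A string is *realizable* if it is a prefix of some transcript. Keys need only be defined for realizable strings.

We access the process through a **cursor**, which holds a realizable string w, initially empty. It supports three operations:

- `key()` returns K(w).
- `push(β)` appends the bit β to w.
- `pop()` removes the last bit of w.

To *run r* means to execute `push([key() ≤ r])` repeatedly.

Let c_i(r) = σ₁(r) + … + σ_i(r), with c₀(r) = 0. The process is **monotone** if every c_i is a nondecreasing function of r. The individual bits need not be monotone in r.

**Theorem 1.** *Consider a monotone process of length N ≥ 2 and an unknown real r\*. Call r feasible if r ≥ r\*. Suppose that:*

*(a) any two values with the same transcript are both feasible or both infeasible;*

*(b) the feasibility of a given r can be decided by running r from the empty string, with O(N) additional time.*

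*Then r\* can be computed deterministically with O(N log⁵ N) cursor operations and O(N log⁵ N) additional time.*

## 3. Proof of Theorem 1

### 3.1 Parameters

We may lengthen the process by appending steps with key +∞. This preserves monotonicity and all other hypotheses. So assume N ≥ 64, and set

$$L=\lceil\log_2N\rceil,\qquad H=\Big\lfloor \frac{\log N}{\log (L^2)}\Big\rfloor,\qquad b=\lceil N^{1/H}\rceil .$$

Then 1 ≤ H ≤ L and L² ≤ N^{1/H} < L^{2+2/H}. Since H = Θ(L/log L), we have L^{2/H} = O(1). Hence

$$L^2\le b=O(L^2),\qquad N\le b^H\le N(1+1/L^2)^H\le 2N .$$

Pad the process to length N′ = b^H.

### 3.2 Truncated tests

For −∞ ≤ lo < hi ≤ +∞, let [lo,hi) denote the nonempty set of reals r with lo ≤ r < hi. Such an interval is **settled to x** if the transcripts of all its members share their first x bits.

A *window* (x,y] is a range of steps. Its length is m = y − x. Define the **rank** of r in this window by

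$$\rho_{x,y}(r)=\sum_{i=x+1}^{y}\big(c_i(r)-c_x(r)\big).$$

**Lemma 2.** *Let I be settled to x, and write ρ = ρ_{x,y}.*

1. *On I, the function ρ is nondecreasing and takes integer values in [0,m²].*
2. *If ρ is constant on a subinterval of I, that subinterval is settled to y.*
3. *Suppose the cursor's string has length at most y and extends the common x-bit prefix of I. Then for any r ∈ I we can compute ρ(r), and restore the cursor, with O(m) operations and time.*

*Proof.* On I, the function c_x is constant. Each summand of ρ is therefore nondecreasing on I, and it is an integer between 0 and m. This proves (1).

If r < r′ lie in I and have equal rank, then all corresponding summands are equal. So c_i(r) = c_i(r′) for every i ≤ y. As σ_i = c_i − c_{i−1}, this proves (2).

For (3), pop to length x, saving the removed bits. Run r for m steps and compute the sum. Then pop to length x again and push the saved bits. ∎

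### 3.3 The algorithm

A **guide** is a function g that labels real numbers *low* or *high*. Evaluating a guide may move the cursor, but must restore it. We construct a procedure with the following specification.

> **Settle(x, y, I, g).**
>
> *Input.* The length y − x is a power of b. The interval I = [lo₀,hi₀) is settled to x, and the cursor holds its common x-bit prefix. The guide g is defined on I.
>
> *Output.* A nonempty interval [lo,hi) ⊆ I such that:
>
> (S1) it is settled to y, and the cursor holds its common y-bit prefix;
>
> (S2) lo = lo₀ or g(lo) = low, and also hi = hi₀ or g(hi) = high.

```
Settle(x, y, [lo,hi), g):
 1  m := y − x
 2  if m = 1:
 3      κ := key()
 4      if lo < κ < hi:
 5          if g(κ) = low then lo := κ else hi := κ
 6      push([κ ≤ lo]);  return [lo,hi)
 7  z := x;  α := 0;  ω := m²
 8  while z < y and α < ω:
 9      μ := ⌊(α+ω)/2⌋
10      define g′(r) = low if ρ_{x,y}(r) ≤ μ, and high otherwise
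11      [u,v) := Settle(z, z + m/b, [lo,hi), g′)
12      if u > lo and g(u) = high:                      (failure)
13          hi := u;  ω := μ;    pop to length z
14      else if v < hi and g(v) = low:                  (failure)
15          lo := v;  α := μ+1;  pop to length z
16      else:                                           (success)
17          [lo,hi) := [u,v);  z := z + m/b
18  pick any r in [lo,hi) and run r until the cursor has length y
19  return [lo,hi)
```

The guide g′ is evaluated on demand, using Lemma 2(3). It is a truncated test on the window (x,y], and **it never calls g**.

**Lemma 3.** *Settle meets its specification. Each call has at most b successes and at most F = 2L + 3 failures.*

*Proof.* We use induction on m.

Let m = 1. After lines 4–5 the interval is nonempty and satisfies (S2). Moreover, either κ ≤ lo or κ ≥ hi. In the first case the next bit is 1 for every r in the interval, and in the second case it is 0. Line 6 pushes this bit, so (S1) holds.

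Let m > 1 and write ρ = ρ_{x,y}. We claim that the following hold whenever line 8 is reached:

- (I1) [lo,hi) is a nonempty subinterval of I that is settled to z, and the cursor holds its common z-bit prefix.
- (I2) The endpoints lo and hi satisfy (S2).
- (I3) α ≤ ρ(r) ≤ ω for all r ∈ [lo,hi).

They hold initially, by the input condition and Lemma 2(1). Suppose they hold at the start of an iteration. By (I1), the call in line 11 has a valid input. By induction it returns u,v with lo ≤ u < v ≤ hi. There are three cases.

*Line 13 is executed.* Since u > lo, property (S2) of the recursive call gives g′(u) = low, that is, ρ(u) ≤ μ. We have u ∈ I, so Lemma 2(1) gives ρ ≤ μ on the new interval [lo,u). This proves (I3). The new interval is a nonempty subset of the old one, so (I1) holds after popping. Finally, g(u) = high gives (I2).

*Line 15 is executed.* Since v < hi, property (S2) of the recursive call gives ρ(v) ≥ μ + 1. We have v ∈ I, so ρ ≥ μ + 1 on the new interval [v,hi). This proves (I3). Invariant (I1) holds as before, and g(v) = low gives (I2).

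*Line 17 is executed.* Property (S1) of the recursive call gives (I1). The test in line 12 was false, so u = lo or g(u) = low. The test in line 14 was false, so v = hi or g(v) = high. Hence (I2) is preserved. Invariant (I3) is preserved because the interval only shrinks.

This proves the claim. Each success increases z by m/b, so there are at most b successes. Each failure replaces the nonnegative integer ω − α by at most ⌊(ω − α)/2⌋. Initially ω − α = m² ≤ 4N² ≤ 2^{2L+2}, so there are at most 2L + 3 failures.

The loop therefore ends, with z = y or α = ω. If z = y, the interval is settled to y by (I1). If α = ω, it is settled to y by (I3) and Lemma 2(2). Line 18 then establishes (S1), and (S2) is (I2). ∎

### 3.4 Recovering r\*

Call Settle(0, N′, ℝ, g₀), where g₀(r) = high exactly when r is feasible. Let [lo,hi) be the result. By (S2),

$$lo<r^*\le hi .$$

If r\* < hi, the interval contains both r\* and a smaller real. By (S1) they have the same transcript, although only one of them is feasible. This contradicts (a). Hence **r\* = hi**.

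### 3.5 Running time

A call at recursion depth d, where 0 ≤ d ≤ H, has window length m_d = N′/b^d. By Lemma 3 there are at most (b+F)^d such calls. Their total window length is at most

$$N'\Big(1+\frac Fb\Big)^{d}\le 2N\exp\!\Big(\frac{(2L+3)L}{L^2}\Big)=O(N).\tag{1}$$

Charge to each call its own work, including the evaluations of its guide g in lines 5, 12 and 14, but excluding its recursive calls. A call evaluates its guide at most 2(b+F) = O(b) times, always at a real in its input interval.

At depth d ≥ 1, the guide is a rank test on the parent's window. The argument lies in the parent's input interval. The cursor extends the parent's starting prefix and does not pass the end of the parent's window. So Lemma 2(3) applies, and one evaluation costs O(m_{d−1}) = O(b·m_d).

At depth 0, we evaluate g₀ by popping to the empty string, applying (b), and restoring the cursor. This costs O(N).

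The remaining work of a call consists of the pops after failures, line 18, and bookkeeping. It costs O(F·m_d/b + m_d + b).

Thus a call at depth d is charged O(b²m_d). By (1), the total over all depths is

$$O\big(b^2N(H+1)\big)=O(N\log^5N).$$

The cursor only ever holds realizable strings: every push either extends the transcript of some real or restores an earlier string. This proves Theorem 1. ∎

## 4. Reverse shortest paths

In this section δ: V × V → ℝ is arbitrary. It need not be symmetric or satisfy the triangle inequality.

A *dynamic bichromatic closest pair* (BCP) structure maintains disjoint sets Red, Blue ⊆ V under insertions and deletions. It reports a pair (u,v) ∈ Red × Blue minimizing δ(u,v).

**Theorem 4.** *If a dynamic BCP structure for δ takes amortized time τ(n) ≥ 1 per operation, then RSP can be solved in O(n τ(n) log⁵ n) time.*

*Proof.* We express BFS as a monotone process.

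**The process.** A configuration consists of a partition of V into Red, Blue and a stack S, together with a mode, *scan* or *commit*. Initially Red = {s}, Blue = V∖{s}, the stack is empty, and the mode is scan.

- In **scan** mode, the key is the distance of a closest red–blue pair, or +∞ if Blue is empty. On bit 1, move the blue member of that pair to S. On bit 0, switch to commit mode if S is nonempty, and otherwise do nothing.
- In **commit** mode, the key is −∞, so the bit is always 1. Move the top of S to Red. If S is now empty, switch to scan mode.

Each push makes at most one BCP update. We record the object moved and the previous mode, so a pop can reverse the step with one insertion or deletion. We never roll back the memory of the BCP structure, so its amortized bounds apply to the whole sequence of operations. Thus initialization costs O(nτ(n)), and each cursor operation costs O(τ(n)) amortized.

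**The transcript.** Let B_j(r) be the set of objects reachable from s in G_r with at most j edges. Put ℓ_j = |B_j(r)| − |B_{j−1}(r)|. For the moment, let the process run forever with the value r. We show by induction that it proceeds in rounds, where round j starts in scan mode with Red = B_{j−1}(r) and S empty.

Red does not change during the scan. The successive keys are therefore the values

$$\min_{u\in B_{j-1}(r)}\delta(u,v),\qquad v\notin B_{j-1}(r),$$

in nondecreasing order, followed by +∞, up to the first key that exceeds r. So the scan moves exactly B_j(r)∖B_{j−1}(r) to S and produces the bits 1^{ℓ_j}0. The commit steps then produce 1^{ℓ_j} and leave Red = B_j(r). This completes the induction, and the transcript is

$$1^{\ell_1}\,0\,1^{\ell_1}\;\;1^{\ell_2}\,0\,1^{\ell_2}\;\;1^{\ell_3}\,0\,1^{\ell_3}\cdots\tag{2}$$

This description also shows that the sequence of keys does not depend on how ties between closest pairs are broken. So K(w) is well defined for every realizable string w.

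**Monotonicity.** By (2), the j-th zero is at position

$$\pi_j(r)=j+|B_j(r)|+|B_{j-1}(r)|-2 .$$

If r ≤ r′, then G_r ⊆ G_{r′}, so B_j(r) ⊆ B_j(r′). Thus every π_j is nondecreasing in r. It follows that

$$c_i(r)=i-\big|\{j:\pi_j(r)\le i\}\big|$$

is nondecreasing in r.

**The remaining hypotheses.** Truncate the process at N = 3n steps. Since k < n, we have π_k(r) < N for every r. A value r is feasible exactly when t ∈ B_k(r), and the feasible values form a closed ray [r\*,∞).

The transcript determines |B_k(r)|. The sets B_k(r) are nested as r varies, so equal sizes imply equal sets. This gives (a). For (b), run r and check whether t leaves Blue before the k-th zero.

Theorem 1 now yields r\* in the stated time. To obtain an optimal path, run r\* once more and record the red partner of each object as it leaves Blue. ∎

### Geometric instances

We use the following published results.

- **(D1)** Chan [6]. The Euclidean bichromatic closest pair of planar point sets can be maintained deterministically in O(log⁴ n) amortized time per update.
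- **(D2)** Eppstein [8]. Suppose nearest-neighbor queries under δ, insertions and deletions each take amortized time T(n), for both colors. Then a bichromatic closest pair can be maintained in O(T(n) log² n) amortized time per update. With the structures of Agarwal and Matoušek [2], this gives O(n^{1−2/(⌈d/2⌉+1)+ε}) time for points in ℝ^d, for fixed d and ε > 0.
- **(D3)** Kaplan, Mulzer, Roditty, Seiferth and Sharir [11]. Planar additively weighted Euclidean nearest-neighbor queries, insertions and deletions take polylogarithmic expected amortized time.
- **(D4)** Agarwal, Kaplan, Katz and Sharir [1]. A set of pairwise disjoint planar segments supports insertions, deletions and nearest-segment queries in polylogarithmic amortized time. The query segments must come from a pairwise disjoint family, and each must be disjoint from the segments currently stored.

For the randomized structures, we break ties by a fixed rule, using the usual symbolic perturbation. Our sequence of operations is then independent of their random choices.

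**Corollary 5.** *RSP can be solved:*

1. *for points in the plane, in O(n log⁹ n) deterministic time;*
2. *for disks of arbitrary radii in the plane, in Õ(n) expected time;*
3. *for pairwise disjoint segments in the plane, in Õ(n) expected time;*
4. *for points in ℝ^d, in O(n^{2−2/(⌈d/2⌉+1)+ε}) time, which is O(n^{4/3+ε}) for d = 3, 4.*

*In each case the distance between two objects is their minimum Euclidean distance.*

*Proof.* Apply Theorem 4. Part 1 uses (D1), and part 4 uses (D2).

For part 2, let δ be the distance between the centers minus the sum of the radii. A nearest-neighbor query under δ is an additively weighted query, so (D2) and (D3) apply. The distance between two disks is max(0,δ), so the answer is max(0,r\*).

For part 3, use (D2) and (D4). Each query is an input segment of one color, asked against stored input segments of the other color. The disjointness conditions of (D4) therefore hold. ∎

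## 5. Discrete Fréchet distance with one-sided shortcuts

We first solve a matrix problem.

**Lemma 6.** *Let W be an arbitrary real matrix with p ≥ 1 rows and q ≥ 1 columns, whose entries can be evaluated in constant time. Then*

$$\operatorname{val}(W)=\min_{1\le i_1\le\cdots\le i_q\le p}\ \max_{1\le j\le q}W(i_j,j)$$

*can be computed deterministically in O((p+q) log⁵(p+q)) time.*

*Proof.* Define a process of length N = p + q. For a string with z zeros and c ones, the key is W(z+1,c+1) if z < p and c < q, and +∞ otherwise. Each cursor operation takes constant time.

To prove monotonicity, fix r ≤ r′. We show c_i(r) ≤ c_i(r′) by induction on i, the case i = 0 being trivial. If c_i(r) < c_i(r′), one more step cannot reverse the order. If c_i(r) = c_i(r′), the two runs see the same key next, so σ_{i+1}(r) ≤ σ_{i+1}(r′).

Running r is the natural greedy algorithm. Starting from a₀ = 1, it takes a_j to be the least row a ≥ a_{j−1} with W(a,j) ≤ r. It finds all of a₁,…,a_q exactly when c_N(r) = q, and in that case val(W) ≤ r.

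Conversely, suppose i₁ ≤ … ≤ i_q satisfy W(i_j,j) ≤ r for all j. By induction on j, the row a_j exists and a_j ≤ i_j. So the greedy algorithm succeeds.

Hence r ≥ val(W) if and only if c_N(r) = q. This gives (a) and (b), and Theorem 1 applies. ∎

Now let P = (P₁,…,P_p) and Q = (Q₁,…,Q_q), with p + q = n. Put D(i,j) = δ(P_i,Q_j). A *traversal* goes from position (1,1) to position (p,q) by moves

$$(i,j)\to(i,j+1)\qquad\text{or}\qquad(i,j)\to(i',j)\ \text{ with } i'>i .$$

Its cost is the maximum of D over the positions visited. The discrete Fréchet distance with one-sided shortcuts is the minimum cost of a traversal [4, 7].

**Theorem 7.** *For any function δ that can be evaluated in constant time, this distance can be computed deterministically in O(n log⁵ n) time.*

*Proof.* If q = 1, the answer is max{D(1,1), D(p,1)}. Otherwise define the p × (q−1) matrix

$$W(i,j)=\max\{D(i,j),\,D(i,j+1)\}.$$

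Given a traversal, let i_j be the row in which it moves from column j to column j+1. The sequence (i_j) is nondecreasing. The traversal visits (1,1), (p,q), and all the positions (i_j,j) and (i_j,j+1).

Conversely, every nondecreasing sequence (i_j) gives a traversal that visits only these positions, by making at most one jump in each column. The distance therefore equals

$$\max\{D(1,1),\ D(p,q),\ \operatorname{val}(W)\},$$

and Lemma 6 computes it. ∎

## 6. What remains open

Two kinds of problems treated in [7] are not covered here. In *weighted* RSP, the budget bounds the total length of the path instead of its number of edges. Progress is then measured by real distances, and I do not know a substitute for the integer rank of Lemma 2. For visibility graphs over terrains, Theorem 4 applies, but I do not know a BCP structure with polylogarithmic update time. It is also open whether the O(log⁵ N) overhead in Theorem 1 can be reduced to O(log N).
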